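\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amscd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\labelenumi}{\alph{enumi})}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\et}{\mathrm{et}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\colim}{\operatornamewithlimits{colim}}
\newcommand{\proof}{\noindent{\it Proof. }}
\newcommand{\proofend}{\hfill Q.E.D.\par\medskip}

\begin{document}
\title{Finiteness of Kato homology over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Kato's conjecture for smooth and proper schemes over a finite field,
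including its $p$-part, without resolution of singularities. More generally, we
identify the Kato homology of any scheme of finite type with the homology of its
Berkovich space, and deduce that higher Chow groups of zero-cycles with finite
coefficients are finite.
\end{abstract}

\section{Introduction}
Kato conjectured that for a connected, smooth and proper scheme $X$ over a finite
field $\F_q$ of characteristic $p$, and for every $m\geq 1$, the complex
\begin{equation}\label{kato}
\cdots\to\bigoplus_{x\in X_{(s)}}H^{s+1}_\et(k(x),\Z/m(s))\to\cdots\to
\bigoplus_{x\in X_{(0)}}H^{1}_\et(k(x),\Z/m)
\end{equation}
is exact in positive degrees and has homology $\Z/m$ in degree $0$ \cite{kato}.
Here $X_{(s)}$ is the set of points of dimension $s$. For curves this is the Hasse
principle for the Brauer group, and the case of surfaces is due to Kato.
Colliot-Th\'el\`ene \cite{ct} and Suwa \cite{suwa} treated the degrees at most $3$.
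Jannsen \cite{jannsen} and Jannsen-Saito \cite{js} proved the conjecture under
resolution of singularities, and for projective $X$ the latter obtained it
unconditionally in degrees at most $4$. Kerz and Saito \cite{ks} settled the case
$p\nmid m$, using Gabber's alterations of degree prime to $l$. Such alterations
are not available for $l=p$, and to our knowledge the $p$-part has remained open
in degrees at least $5$.

For any separated $X$ of finite type over $\F_q$, Geisser \cite{fg} constructed a
long exact sequence
\begin{equation}\label{les}
\cdots\to H_i^c(X,A)\to H_{i+1}^F(X,A)\to H_{i+1}^K(X,A)\to H_{i-1}^c(X,A)\to\cdots
\end{equation}
relating higher Chow groups of zero-cycles, Frobenius homology and Kato homology;
for $A=\Z/m$ the last theory is the homology of \eqref{kato}. He conjectured that
these groups, and their analogs for cycles of dimension $n$, are finitely
generated for $A=\Z$ and finite for $A=\Z/m$ \cite[Conj.~2.5, 2.9]{fg}. For $n=0$
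he proved finiteness if $p\nmid m$, or if resolution of singularities holds
\cite[Thm.~2.13]{fg}.

In this article we remove the hypothesis, and we compute Kato homology in terms of
the topological space $X^\an$ which Berkovich attaches to $X$ over the trivially
valued field $\F_q$.

\begin{theorem}\label{main}
Let $X$ be separated and of finite type over $\F_q$, and let $m\geq 1$ be any
integer.
\begin{enumerate}
\item There are natural isomorphisms
$H_i^K(X,\Z/m)\cong \Hom(H^i_c(X^\an,\Z/m),\Q/\Z)$.
\item The groups $H_i^c(X,\Z/m)$, $H_i^F(X,\Z/m)$ and $H_i^K(X,\Z/m)$ are finite.
\item Assume that $X$ is connected, and either smooth and proper, or the quotient
of a smooth projective scheme by a finite group. Then $H_0^K(X,\Z/m)\cong\Z/m$,
and $H_i^K(X,\Z/m)=0$ for $i>0$.
\end{enumerate}
\end{theorem}

Thus Kato's conjecture over finite fields holds in full, and it extends to quotient
singularities, wild ones included. With integral coefficients we deduce that
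$CH_0(X,i)$ is the sum of a finite group and a $\Q$-vector space for smooth and
proper $X$ and $i>0$, and that Geisser's finite generation conjecture for $n=0$ is
equivalent to Parshin's conjecture for zero-cycles. We do not prove Parshin's
conjecture, and we prove nothing new for $n>0$ or for Kato's conjectures in mixed
characteristic. The recent preprints \cite{tian} and \cite{sun} concern resolution
of singularities and the conjectures of Tate and Parshin; we have not verified
them and do not use them.

The idea of comparing Kato homology to a combinatorial homology theory, by means
of ample divisors, weights and the Bloch-Kato conjecture, is taken from
\cite{jannsen,js,ks}, where the theory is built from dual complexes. It was applied
to quotient singularities in \cite{ksquot}. Berkovich \cite{bertate} showed that
$X^\an$ computes rational cohomology of weight zero, and the contraction of $X^\an$
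used below goes back to Berkovich \cite{bercontr} and Thuillier \cite{thuillier}.
What is new here is an argument in which the degree of an alteration plays no role.
We show that the quotient $X'/G$ of a Galois alteration is as good as a resolution
for the homology of Berkovich spaces (Proposition \ref{purity}). Bertini's theorem
does not apply to $X'/G$. We therefore multiply $X'$ by a curve on which $G$ acts
freely, obtained from the Godeaux-Serre construction \cite{serre}. This makes the
quotient smooth and does not change its homology (Lemma \ref{free}).

\section{Borel-Moore homology theories}
Schemes are separated and of finite type over $k=\F_q$. We write
$\bar X=X\times_k\bar k$, and $\Gamma$ for the infinite cyclic group generated by
the Frobenius $\varphi$. The letter $G$ denotes a finite group acting by
$k$-automorphisms, $l$ is a prime which may be equal to $p$, and
$A^*=\Hom(A,\Q/\Z)$. A universal homeomorphism is a finite, radicial and surjective
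map.

By a homology theory we mean a sequence of functors $H_i$, covariant for proper
maps and contravariant for open immersions, with natural localization sequences
$$\cdots\to H_i(Z)\to H_i(X)\to H_i(X-Z)\to H_{i-1}(Z)\to\cdots$$
for closed $Z\subseteq X$; see \cite[\S 1]{ks}. For a finitely generated field $K$
over $k$ we put $H_i(K)=\colim H_i(V)$, where $V$ runs through the dense open
subschemes of a model of $K$. There is a functorial niveau spectral sequence
\begin{equation}\label{niveau}
E^1_{s,t}=\bigoplus_{x\in X_{(s)}}H_{s+t}(k(x))\Rightarrow H_{s+t}(X).
\end{equation}

\subsection{Frobenius homology and Kato homology}
Let $\Z^c(X)=z_0(X,*)$ be Bloch's complex, whose homology is $CH_0(X,*)$. The
following is the case $n=0$ of \cite[Def.~2.1]{fg}.

\begin{definition}
For an abelian group $A$, the groups $H_i^c(X,A)$, $H_i^F(X,A)$ and $H_i^K(X,A)$
are the homology groups of $\Z^c(X)\otimes A$, of the cone of $\varphi-1$ on
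$\Z^c(\bar X)\otimes A$, and of $(\Z^c(\bar X)\otimes A)_\Gamma$, respectively.
\end{definition}

These are homology theories related by \eqref{les} \cite[Prop.~2.3]{fg}. The
integral complexes consist of free abelian groups, so all three theories have
coefficient sequences. As usual, $\Z/m(d)$ is $\mu_m^{\otimes d}$ if $p\nmid m$,
and $W_r\Omega^d_{\log}[-d]$ if $m=p^r$. We need the following known results.

\begin{theorem}\label{known}
a) For finite $A$ there is an isomorphism of homology theories
$H_i^F(X,A)\cong H^i_c(X_\et,A^*)^*$, natural in $A$. These groups are finite.

b) If $V$ is smooth of pure dimension $d$, then
$H_i^F(V,\Z/m)\cong H^{2d+1-i}_\et(V,\Z/m(d))$. If $V$ is moreover affine, this
group vanishes for $i<d$.

c) If $K$ has transcendence degree $d$, then $H_i^c(K,\Z/m)$ vanishes for $i<d$
and is $K_d^M(K)/m$ for $i=d$. The map $H_i^c(K,\Z/m)\to H_{i+1}^F(K,\Z/m)$ is
bijective for $i\geq d$.
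\end{theorem}

For a) and b) see \cite{duality} and \cite[\S1]{ks}. The last assertion of c) is
the Beilinson-Lichtenbaum conjecture for fields, proved in \cite{voevodsky,bkbl}
for $p\nmid m$ and in \cite{bk,gl} for $m=p^r$.

\begin{lemma}\label{row}
a) The group $H_i^K(X,\Z/m)$ is the $i$th homology of the row $E^1_{*,0}$ in the
spectral sequence \eqref{niveau} for $H^F_*(-,\Z/m)$.

b) If $K$ has transcendence degree $d$, then
$H_d^F(K,\Z/l^r)\to H_d^F(K,\Q_l/\Z_l)$ is injective.
\end{lemma}

\proof
a) Let $K$ have transcendence degree $d$. By \eqref{les} and Theorem
\ref{known} b), c), the group $H_i^K(K,\Z/m)$ vanishes for $i\neq d$, and
$H_d^F(K,\Z/m)\cong H_d^K(K,\Z/m)$. Hence \eqref{niveau} for Kato homology has a
single row, and it is isomorphic to the given one.

b) The kernel is $H^F_{d+1}(K,\Q_l/\Z_l)/l^r$, and
$H^F_{d+1}(K,\Q_l/\Z_l)\cong K_d^M(K)\otimes\Q_l/\Z_l$ is divisible.
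\proofend

By \cite{jss}, the row in a) is Kato's complex \eqref{kato} up to the signs of the
differentials.

\subsection{Analytic homology}
If $X=\Spec R$, then $X^\an$ is the set of multiplicative seminorms $|\cdot|_x$ on
$R$, with the weakest topology for which all functions $x\mapsto|f|_x$ are
continuous. These seminorms are ultrametric and trivial on $k$. In general $X^\an$
is obtained by gluing. It is locally compact and Hausdorff, and the functor
$X\mapsto X^\an$ preserves open immersions, closed immersions, their complements,
and proper maps \cite[\S3.5]{berbook}. Since $k$ is countable, $X^\an$ has a
countable basis and hence is metrizable.

A universal homeomorphism induces a homeomorphism, because an absolute value
extends uniquely to a purely inseparable extension. If $G$ acts on a
quasi-projective $X$, then
$$X^\an/G\cong (X/G)^\an.$$
Indeed, the map is proper. It is bijective because $G$ is transitive on the fibers
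of $X\to X/G$, the residue field extensions are normal with automorphisms induced
by $G$, and the extensions of an absolute value to a normal extension are
conjugate.

\begin{definition}
For finite $A$ we define analytic homology by
$$H_i^\an(X,A)=H^i_c(X^\an,A^*)^*,$$
using sheaf cohomology with compact support of the topological space $X^\an$.
We put $H_i^\an(X,\Q_l/\Z_l)=\colim_r H_i^\an(X,\Z/l^r)$.
\end{definition}

This is a homology theory with coefficient sequences. Berkovich's comparison
theorem \cite[\S7.1]{beretale} states that
$H^i_c(X_\et,\mathcal F)\cong H^i_c(X^\an_\et,\mathcal F^\an)$ for every torsion
sheaf $\mathcal F$; the orders are allowed to be divisible by $p$. We obtain maps
$$H^i_c(X^\an,A^*)\to H^i_c(X^\an_\et,A^*)\cong H^i_c(X_\et,A^*).$$
Both arrows come from inverse image functors, which are exact and commute with
extension by zero. Thus the dual map
$$\rho:H_i^F(X,A)\to H_i^\an(X,A)$$
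is a morphism of homology theories, natural in $A$.

\section{Smooth schemes and their quotients}
\subsection{Taylor expansions}
We call an integral affine scheme $V=\Spec R$ with an \'etale map
$(z_1,\dots,z_d):V\to\A^d$ a \emph{chart}. Charts form a basis of the topology of
any smooth scheme. The completion of $R\otimes_kR$ along the diagonal is
$R[[T_1,\dots,T_d]]$, where $R$ acts through the first factor and
$T_i=1\otimes z_i-z_i\otimes1$. Let $\tau(f)=\sum_\nu\partial_\nu(f)T^\nu$ be the
image of $1\otimes f$. For $x\in V^\an$ and $t\geq0$ we set
\begin{equation}\label{taylor}
|f|_{h(x,t)}=\sup_\nu|\partial_\nu f|_x\,t^{|\nu|}.
\end{equation}
Let $V^\circ\subseteq V^\an$ be the compact set of seminorms which are bounded by
$1$ on $R$.

\begin{lemma}\label{chart}
a) If $N\subseteq V^\an$ is relatively compact, then \eqref{taylor} defines a
continuous map $h:N\times[0,\delta]\to V^\an$ for some $\delta>0$.

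b) Formula \eqref{taylor} defines a continuous map
$h:V^\circ\times[0,1]\to V^\circ$, and $h(x,1)$ is the trivial norm. This map is
independent of the coordinates, and compatible with passing to affine open
subschemes.

In both cases $h(x,0)=x$, and $h(x,t)$ lies over the generic point of $V$ for $t>0$.
\end{lemma}

\proof
We first note that for $f\neq0$ the $\partial_\nu f$ generate the unit ideal. If
$\kappa$ is the residue field of a closed point, then $R\to R[[T]]\to\kappa[[T]]$
is the map to the completed local ring of $V_\kappa$ at the corresponding rational
point. It is injective because $R$ is a domain, so some $\partial_\nu f$ does not
vanish at the point. In particular $|f|_{h(x,t)}>0$ for $t>0$, which gives the
last assertion.

a) Write $R=k[z,y_1,\dots,y_s]/(F_1,\dots,F_s)$ with
$\det(\partial F_i/\partial y_j)$ invertible in $R$ \cite[Tag 00U9]{stacks}, and
put $\eta_j=\tau(y_j)-y_j$. Expanding $F_i(z+T,y+\eta)=0$ and inverting the
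Jacobian, we get equations $\eta_j=P_j(T,\eta)$. Here the $P_j$ are polynomials
over $R$, each of whose monomials is one of the $T_i$ or has degree at least $2$.
Let $B\geq1$ bound their coefficients on $N$. Then
$$|\partial_\nu y_j|_x\leq B^{2|\nu|-1}\qquad(x\in N,\ \nu\neq0)$$
by induction on $|\nu|$: a monomial of degree $e\geq2$ only involves coefficients
of lower order, and contributes at most $B\cdot B^{2|\nu|-e}$. As the $z_i$ and
$y_j$ generate $R$, every $f$ satisfies $|\partial_\nu f|_x\leq c_fB^{2|\nu|}$ on
$N$ for some constant $c_f$. Take $\delta<B^{-2}$. Then $\tau(f)$ converges on the
polydisc of radius $\delta$ over the completed residue field of $x$, and
\eqref{taylor} is its Gauss norm of radius $t$, hence is multiplicative. It is a
uniform limit of finite maxima of continuous functions of $(x,t)$, hence is
continuous.

b) On $V^\circ$ we have $|\partial_\nu f|_x\leq1$, so the same argument applies for
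$t<1$. If $f\neq0$, choose $e$ such that the $\partial_\nu f$ with $|\nu|\leq e$
generate the unit ideal. Then $t^e\leq|f|_{h(x,t)}\leq1$, which proves the
assertions at $t=1$. For a second system of coordinates, the $T_i'$ are power
series in $T$ over $R$ without constant term, so they have Gauss norm at most $t$.
Hence the Gauss norm for $T$ is bounded by the Gauss norm for $T'$, and by symmetry
they agree. Finally, $\tau$ commutes with restriction to affine open subschemes.
\proofend

\begin{proposition}[Berkovich, Thuillier]\label{contract}
Let $X$ be smooth and proper with an action of $G$. There is a continuous
$G$-equivariant map $h:X^\an\times[0,1]\to X^\an$ with $h(x,0)=x$, such that
$h(x,t)$ lies over a generic point for $t>0$, and $h(x,1)$ is the trivial norm on
the function field of the component containing $x$. In particular, the connected
components of $X^\an/G$ are contractible and are indexed by $\pi_0(X)/G$.
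\end{proposition}

\proof
By the valuative criterion, every point of $X^\an$ has a unique center on $X$. For
a chart $V\subseteq X$, the set $V^\circ$ consists of the points with center in
$V$. A finite cover of $X$ by charts thus gives a finite closed cover of $X^\an$,
with $V^\circ\cap W^\circ=(V\cap W)^\circ$. The maps of Lemma \ref{chart} b) glue.
The result is equivariant because it does not depend on the coordinates.
\proofend

\begin{proposition}\label{purity}
Let $V$ be a chart. Let $X$ be connected, smooth and projective with an action of
$G$, and let $V'\subseteq X$ be open and $G$-stable. If $f:V'/G\to V$ is proper and
dominant, and induces a purely inseparable extension of function fields, then
$$f_*:H_i^\an(V'/G,\Z/m)\to H_i^\an(V,\Z/m)$$
is an isomorphism.
\end{proposition}

\proof
Let $V_0\subseteq V$ be a dense open subscheme over which $f$ is a universal
homeomorphism. Let $N\subseteq V^\an$ be open and relatively compact, and put
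$N_0=N\cap V_0^\an$.

The inclusion $N_0\to N$ is a homotopy equivalence. Indeed, take $h$ as in Lemma
\ref{chart} a). Every point of $N$ has a neighborhood $O$ such that
$h(O\times[0,t])\subseteq N$ for some $t>0$. Using a partition of unity we find a
continuous function $\epsilon:N\to(0,\delta]$ with $h(x,t)\in N$ for
$t\leq\epsilon(x)$. The homotopy $(x,s)\mapsto h(x,s\epsilon(x))$ starts at the
identity, preserves $N_0$, and maps $N$ into $N_0$ for $s=1$.

Let $N'$ and $N_0'$ be the preimages of $N$ and $N_0$ in $V'^{\an}\subseteq X^\an$.
We apply the same argument to the map $h$ of Proposition \ref{contract}, replacing
$\epsilon(x)$ by $\min_{g\in G}\epsilon(gx)$. This shows that $N_0'/G\to N'/G$ is a
homotopy equivalence. Since $N_0'/G\to N_0$ is a homeomorphism, $N'/G\to N$ is a
homotopy equivalence.

The sets $N$ form a basis of the topology, hence $Rf^\an_*\Z/m=\Z/m$. As $f^\an$ is
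proper, it induces an isomorphism on cohomology with compact support.
\proofend

\subsection{Alterations}
\begin{definition}
A pair $(X,D)$ consists of a smooth projective scheme $X$ of pure dimension, and a
union $D=D_1\cup\dots\cup D_n$ of smooth divisors, such that every intersection
$\bigcap_{j\in I}D_j$ is empty or smooth of pure codimension $|I|$. The $D_j$ need
not be connected. It is a $G$-pair if $G$ acts on $X$ and preserves each $D_j$.
\end{definition}

We use de Jong's theorem in the following form \cite[Thm.~5.13]{dejong}; see also
\cite[Exp.~X, \S2]{ilo}. The $D_j$ are the orbits of the components of a $G$-strict
normal crossing divisor.

\begin{theorem}[de Jong]\label{dj}
Let $S$ be integral and projective, and let $Z\subsetneq S$ be closed. There exist
a finite group $G$, a $G$-pair $(X,D)$ with $X$ connected, and a $G$-invariant
alteration $\pi:X\to S$, such that $\pi^{-1}Z\subseteq D$ and $k(X)^G$ is purely
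inseparable over $k(S)$.
\end{theorem}

\begin{lemma}\label{devissage}
Let $\mathcal P$ be a class of schemes containing the empty scheme. Assume:
\begin{enumerate}
\item If $Z\subseteq X$ is closed and two of $Z$, $X$, $X-Z$ are in $\mathcal P$,
then so is the third.
\item The source of a universal homeomorphism is in $\mathcal P$ if and only if its
target is.
\item If $X$ is connected, smooth and projective with an action of $G$, then $X/G$
is in $\mathcal P$.
\end{enumerate}
Then $\mathcal P$ contains all schemes.
\end{lemma}

\proof
We use induction on the dimension $d$. By a), removing a closed subset of dimension
less than $d$ does not affect membership in $\mathcal P$. Together with b), this
reduces us to an integral projective scheme $S$. With the notation of Theorem
\ref{dj}, the map $X/G\to S$ is a universal homeomorphism over a dense open
subscheme, and we conclude by b) and c).
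\proofend

\begin{corollary}\label{finite}
The groups $H_i^\an(X,\Z/m)$ are finite, and vanish for $i>\dim X$.
\end{corollary}

\proof
Finiteness follows from Lemma \ref{devissage} and Proposition \ref{contract}. The
vanishing follows by the same induction, because removing a closed subset of
dimension less than $d$ does not change $H_i^\an$ for $i>d$.
\proofend

The weight argument in the next proof is that of \cite{bertate}.

\begin{proposition}\label{weights}
If $V$ is smooth and affine of pure dimension $d$, then the kernel of
$\rho:H_d^F(V,\Q_l/\Z_l)\to H_d^\an(V,\Q_l/\Z_l)$ is finite.
\end{proposition}

\proof
We define $\Z_l$-cohomology as the inverse limit of the finite groups with
coefficients $\Z/l^r$, and $\Q_l$-cohomology by tensoring with $\Q$. The kernel is
dual to the cokernel of $H^d_c(V^\an,\Z_l)\to H^d_c(V_\et,\Z_l)$. As the target is
a finitely generated $\Z_l$-module, it suffices to prove surjectivity with
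$\Q_l$-coefficients.

Let $H^i_c(\bar X_\et,\Q_l)^{(1)}$ be the generalized eigenspace of $\varphi$ for
the eigenvalue $1$. We claim that
\begin{equation}\label{wt}
H^i_c(X^\an,\Q_l)\to H^i_c(X_\et,\Q_l)\to H^i_c(\bar X_\et,\Q_l)^{(1)}
\end{equation}
is bijective for all $X$ and $i$. Source and target have localization sequences
and are invariant under universal homeomorphisms. By Lemma \ref{devissage} we can
assume that $X=X'/G$ with $X'$ connected, smooth and projective. For $i=0$ the map
is the identity of $\Q_l$. For $i>0$ the source vanishes by Proposition
\ref{contract}. The group $H^i(\bar X_\et,\Q_l)$ embeds into $H^i(\bar X'_\et,\Q_l)$
by summing over $G$, and $1$ is not an eigenvalue on the latter by the Weil
conjectures \cite{deligne}. For $l=p$ we use that $H^i(\bar X'_\et,\Q_p)$ gives the
slope zero part of crystalline cohomology \cite[II.5]{illusie}, to which the Weil
conjectures apply by \cite{km}. This proves the claim.

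By Theorem \ref{known} b) we have $H^{d-1}_c(V_\et,\Q_l)=0$. The Hochschild-Serre
sequence shows that $H^{d-1}_c(\bar V_\et,\Q_l)$ has no $\Gamma$-invariants, hence
no coinvariants. So the second map in \eqref{wt} is injective for $X=V$ and $i=d$,
and the first map is surjective.
\proofend

\section{Hypersurface sections}
In this section homology has coefficients in $\Z/m$. We use Poonen's Bertini
theorem \cite[Thm.~1.3]{poonen}: given finitely many disjoint, connected, smooth,
locally closed subschemes $S_j$ of a projective space over $k$, there is a
hypersurface over $k$ meeting each $S_j$ transversally. In particular, it misses
those of dimension zero.

\begin{lemma}\label{bertini}
a) For every pair $(X,D)$ there is a smooth ample divisor $H$ on $X$ such that
$(X,D\cup H)$ is a pair.

b) For every $G$ there is a geometrically connected, smooth and projective curve
$Y$ on which $G$ acts freely.
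\end{lemma}

\proof
a) Apply Poonen's theorem to the components of the strata
$\bigcap_{j\in I}D_j-\bigcup_{j\notin I}D_j$.

b) We follow \cite{serre}, and can assume $G\neq1$. Let
$\PP=\PP(k[G]\oplus k[G])$, and let $r$ be its dimension. The eigenspaces of any
$g\neq1$ have codimension at least $|G|\geq 2$. Hence the image
$\Sigma\subseteq\PP/G$ of the locus with non-trivial stabilizer has dimension at
most $r-2$, and $\PP/G-\Sigma$ is smooth. We cut $\PP/G$ successively by $r-1$
hypersurfaces. Each is chosen transversal to the part of the previous intersection
outside $\Sigma$, and to a smooth stratification of the part inside $\Sigma$. The
result is a smooth curve disjoint from $\Sigma$. Its preimage $Y$ is a smooth
complete intersection in $\PP$, hence is geometrically connected.
\proofend

The following is a form of the Lefschetz condition of \cite{js,ks} with finite
coefficients.

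\begin{proposition}\label{ample}
Let $(X,D\cup H)$ be a pair of dimension $d$ with $H$ smooth and ample, and let
$U=X-(D\cup H)$. Then $H_i^\an(U)=0$ for $i\neq d$, and
$\rho:H_d^F(U)\to H_d^\an(U)$ is surjective.
\end{proposition}

\proof
We use induction on the number $n$ of the divisors $D_j$. If $n=0$, we can assume
that $X$ is connected. By Proposition \ref{contract}, the analytic homology of $X$
and of $H$ is concentrated in degree $0$, and $\rho$ is bijective in this degree.
This settles the case $d=0$. If $d\geq2$, then $H$ is connected, so
$H_*^\an(U)=0$. If $d=1$, then $H$ is not empty, so $H_0^\an(H)\to H_0^\an(X)$ is
surjective. Hence $H_i^\an(U)=0$ for $i\neq1$, and $H_1^\an(U)$ is the kernel of
this map. The localization sequence for $H^F_*$ shows that $H_1^F(U)$ surjects onto
the kernel.

For $n>0$ put $U'=X-(D_1\cup\dots\cup D_{n-1}\cup H)$ and $U''=U'\cap D_n$, so that
$U=U'-U''$. The induction hypothesis applies to $U'$ in dimension $d$, and to $U''$
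in dimension $d-1$. The vanishing follows by localization. As $U'$ is smooth and
affine, we have $H_{d-1}^F(U')=0$, and obtain a diagram with exact rows
$$\begin{CD}
H_d^F(U')@>>>H_d^F(U)@>>>H_{d-1}^F(U'')@>>>0\\
@VVV@VVV@VVV\\
H_d^\an(U')@>>>H_d^\an(U)@>>>H_{d-1}^\an(U'').
\end{CD}$$
The outer vertical maps are surjective, hence so is the middle one.
\proofend

\begin{lemma}\label{free}
Let $(X,D)$ be a $G$-pair of dimension $d$, and let $Y$ be as in Lemma
\ref{bertini} b). Put $Q=(X\times Y)/G$ and $E=(D\times Y)/G$. Then $(Q,E)$ is a
pair of dimension $d+1$, and the proper map $Q-E\to(X-D)/G$ induces an isomorphism
on analytic homology.
\end{lemma}

\proof
The first statement holds because $X\times Y\to Q$ is finite \'etale and the $D_j$
are $G$-stable. For the second we use induction on the number $n$ of the $D_j$. If
$n=0$, it follows from Proposition \ref{contract}, since
$\pi_0(X\times Y)=\pi_0(X)$. If $n>0$, put $U'=X-(D_1\cup\dots\cup D_{n-1})$ and
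$U''=U'\cap D_n$. The preimage of the closed subspace $U''^{\an}/G$ under the proper
map $(U'\times Y)^\an/G\to U'^{\an}/G$ is $(U''\times Y)^\an/G$. The induction
hypothesis applies to $U'$ and $U''$, and we conclude by comparing the two
localization sequences.
\proofend

\begin{proposition}\label{key}
Let $V$ be a chart of dimension $d$. There is a dense affine open subscheme
$V_1\subseteq V$, independent of $m$, such that the restriction map
$$H_i^\an(V,\Z/m)\to H_i^\an(V_1,\Z/m)$$
is zero for $i<d$, and has image contained in $\rho H_d^F(V_1,\Z/m)$ for $i=d$.
\end{proposition}

\proof
The case $d=0$ is clear, so let $d\geq1$. Choose an integral projective
compactification $S$ of $V$, and apply Theorem \ref{dj} to $Z=S-V$. We get a
$G$-pair $(X,D)$ and a map $f:X/G\to S$. Put $V'=\pi^{-1}V$ and
$U=X-D\subseteq V'$. Let $(Q,E)$ be as in Lemma \ref{free}. Applying Lemma
\ref{bertini} a) twice, we find smooth ample divisors $X_1\subseteq Q$ and
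$X_2\subseteq X_1$ such that $(Q,E\cup X_1)$ and $(X_1,(E\cap X_1)\cup X_2)$ are
pairs. Thus $X_1$ has dimension $d$ and $X_2$ has dimension $d-1$. Let
$g:X_1\to X/G$ be the projection, and put $U_1=X_1-E=g^{-1}(U/G)$.

The closed subset $f(D/G)\cup fg(X_2)$ of $S$ has dimension less than $d$. Let
$V_1\subseteq V$ be a dense affine open subscheme disjoint from it. Then
$V_2=(fg)^{-1}V_1$ is open in $U_1-X_2$ and proper over $V_1$. None of these
choices depends on $m$.

Let $i\leq d$ and $w\in H_i^\an(V)$. By Proposition \ref{purity} we have
$w=f_*w'$ for some $w'\in H_i^\an(V'/G)$. By Proposition \ref{ample}, the analytic
homology of $Q-(E\cup X_1)$ is concentrated in degree $d+1$. Together with Lemma
\ref{free}, this shows that
$$g_*:H_i^\an(U_1)\to H_i^\an(Q-E)\cong H_i^\an(U/G)$$
is surjective. Write $w'|_{U/G}=g_*w_1$. Since push-forward commutes with
restriction to open subschemes, we have
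$$w|_{V_1}=(fg)_*(w_1|_{V_2}).$$
Now we apply Proposition \ref{ample} to $U_1-X_2$. If $i<d$, then $w_1$ restricts
to zero on $U_1-X_2$, hence $w|_{V_1}=0$. If $i=d$, then it restricts to
$\rho(\gamma)$ for some $\gamma\in H_d^F(U_1-X_2)$, hence
$w|_{V_1}=\rho((fg)_*(\gamma|_{V_2}))$.
\proofend

\section{Finite coefficients}
\begin{theorem}\label{fields}
Let $K$ be finitely generated of transcendence degree $d$ over $k$. Then
$H_i^\an(K,\Z/m)=0$ for $i\neq d$, and
$$\rho:H_d^F(K,\Z/m)\to H_d^\an(K,\Z/m)$$
is an isomorphism.
\end{theorem}

\proof
Charts are cofinal among the open subschemes of a model of $K$. The vanishing and
the surjectivity of $\rho$ therefore follow from Corollary \ref{finite} and
Proposition \ref{key}.

To prove injectivity we can assume $m=l^r$. An element of the kernel is represented
by a class $\alpha\in H_d^F(V,\Z/l^r)$ with $\rho(\alpha)=0$, for some chart $V$.
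Let $\alpha'$ be its image in $H_d^F(V,\Q_l/\Z_l)$. Choose $V_1\subseteq V$ as in
Proposition \ref{key}. By Proposition \ref{weights}, there is a power $e$ of $l$
which kills the kernel of
$$\rho:H_d^F(V_1,\Q_l/\Z_l)\to H_d^\an(V_1,\Q_l/\Z_l).$$
Since $H_{d-1}^F(V,\Z/e)=0$, we can write $\alpha'=e\beta$ with
$\beta\in H_d^F(V,\Q_l/\Z_l)$. Then $e\rho(\beta)=0$, so $\rho(\beta)$ comes from
$H_d^\an(V,\Z/e)$. By Proposition \ref{key} with coefficients $\Z/e$, there is a
class $\gamma$ in the image of $H_d^F(V_1,\Z/e)\to H_d^F(V_1,\Q_l/\Z_l)$ with
$\rho(\gamma)=\rho(\beta)|_{V_1}$. Now $e\gamma=0$, and $\beta|_{V_1}-\gamma$ lies
in the kernel of $\rho$. Hence
$$\alpha'|_{V_1}=e(\beta|_{V_1}-\gamma)=0.$$
By Lemma \ref{row} b), the class $\alpha$ vanishes in $H_d^F(K,\Z/l^r)$.
\proofend

\noindent{\it Proof of Theorem \ref{main}.}
By Theorem \ref{fields}, the spectral sequence \eqref{niveau} for analytic homology
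is concentrated in the row $t=0$, and $\rho$ identifies this row with the row $t=0$
for Frobenius homology. With Lemma \ref{row} a) we obtain natural isomorphisms
$H_i^K(X,\Z/m)\cong H_i^\an(X,\Z/m)$, which is a). Kato homology is then finite by
Corollary \ref{finite}, and Frobenius homology is finite by Theorem \ref{known} a).
So b) follows from \eqref{les}. Part c) follows from a) and Proposition
\ref{contract}.
\proofend

Combining Theorem \ref{main} c) with \eqref{les} and Theorem \ref{known}, we get:

\begin{corollary}\label{cycle}
Let $X$ be as in Theorem \ref{main} c). Then
$$H_i^c(X,\Z/m)\cong H^{i+1}(X_\et,\Z/m)^*$$
for all $m$ and all $i\geq0$. If $X$ is smooth of dimension $d$, then the map
$H^j_{\mathcal M}(X,\Z/m(d))\to H^j_\et(X,\Z/m(d))$ from motivic to \'etale
cohomology is bijective for $j\leq2d$.
\end{corollary}

\section{Integral coefficients}
The deductions in this section follow \cite[\S5]{arith}, where Kato's conjecture
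enters through the hypothesis of resolution of singularities.

\begin{theorem}\label{integral}
Let $X$ be as in Theorem \ref{main} c).

a) We have $H_0^K(X,\Z)\cong\Z$, and $H_i^K(X,\Z)\cong CH_0(X,i)\otimes\Q$ for
$i>0$.

b) For $i\geq0$, the torsion subgroup of $CH_0(X,i)$ is finite and dual to
$H^{i+2}(X_\et,\hat\Z)$. For $i>0$, the group $CH_0(X,i)$ is the direct sum of its
torsion subgroup and a $\Q$-vector space.
\end{theorem}

\proof
a) As $\Gamma$ permutes the basis of $\Z^c(\bar X)$ with finite orbits, invariants
and coinvariants agree rationally. Hence
$H_i^K(X,\Z)\otimes\Q\cong CH_0(X,i)\otimes\Q$. By Theorem \ref{main} c) and the
coefficient sequence, $H_i^K(X,\Z)$ is torsion free for $i\geq0$ and divisible for
$i>0$. The group $CH_0(X)$ has rank one, as one sees by joining points by curves.
So $H_0^K(X,\Z)$ is torsion free of rank one. It surjects onto $\Z$ by the degree
map of $\bar X$, hence is isomorphic to $\Z$.

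b) The group $H^j(X_\et,\hat\Z)=\prod_lH^j(X_\et,\Z_l)$ is finite for $j\geq2$. For
smooth projective $X$ this follows from the Weil conjectures and Gabber's theorem
\cite{gabber} that $H^*(\bar X_\et,\Z_l)$ is torsion free for almost all $l$. In
general, let $X'\to X$ be a smooth projective alteration if $X$ is smooth, and the
quotient map otherwise. By a transfer argument the kernel of the pull-back to $X'$
has finite exponent, so finiteness for $X'$ implies finiteness for $X$. Now
Corollary \ref{cycle} gives exact sequences
$$0\to CH_0(X,i)\otimes\Q/\Z\to H^{i+1}(X_\et,\hat\Z)^*\to
CH_0(X,i-1)_{\rm tor}\to0.$$
For $i>0$ the middle group is finite, so the divisible group on the left vanishes.
This identifies the torsion subgroups, and shows that $CH_0(X,i)$ is divisible
modulo torsion for $i>0$. Finally, a finite torsion subgroup is a direct summand.
\proofend

Parshin's conjecture $P_0$ asserts that $CH_0(X,i)$ is torsion for $i>0$ and all
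smooth projective $X$. The next result should be compared with
\cite[Thm.~3.10]{fg} and \cite[Prop.~5.3]{arith}.

\begin{theorem}
The following statements are equivalent:
\begin{enumerate}
\item Conjecture $P_0$.
\item $H_i^K(X,\Z)=0$ for $i>0$ and all smooth projective $X$.
\item The groups $H_i^c(X,\Z)$, $H_i^F(X,\Z)$ and $H_i^K(X,\Z)$ are finitely
generated for all $i$ and all $X$.
\end{enumerate}
\end{theorem}

\proof
Theorem \ref{integral} shows that a) and b) are equivalent, and that c) implies
a). Assume a). We apply Lemma \ref{devissage} to the class of schemes for which the
three theories are finitely generated in every degree. Its first hypothesis holds
by localization.

Let $u$ be a universal homeomorphism. Then $u_*$ is bijective on the cycle complexes
after inverting $p$, both over $k$ and over $\bar k$. With coefficients $\Z/p$, it
is bijective on Frobenius homology by Theorem \ref{known} a), on Kato homology by
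Theorem \ref{main} a), and hence on $H^c_*$ by \eqref{les}. So $u_*$ is bijective on
all three theories with coefficients $\Z$, and the second hypothesis holds.

Finally, let $X=X'/G$ with $X'$ connected, smooth and projective. Push-forward
identifies $(\Z^c(X')\otimes\Q)_G$ with $\Z^c(X)\otimes\Q$. Hence $CH_0(X,i)$ is
torsion for $i>0$, and $CH_0(X)$ has finite torsion and embeds modulo torsion into
$\Z$ by the degree. By Theorem \ref{integral}, the groups $H_i^c(X,\Z)$ and
$H_i^K(X,\Z)$ are finitely generated, and by \eqref{les} so is $H_i^F(X,\Z)$.
\proofend

\end{document}
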